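\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\newtheorem{es}[teo]{Example}
\newtheorem{rem}[teo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Y}{\overline{Y}}
\newcommand{\tk}{\mathfrak{t}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tor}{Tor}

\title{Fundamental groups of real wonderful models\\ inside completed braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

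\begin{document}
\maketitle

\begin{abstract}
Drinfeld's unitarization maps the fundamental group of the real minimal De Concini--Procesi model of a reflection group to the Malcev completion of the pure braid group. We prove that this map is injective in types $A_{n-1}$ and $B_n$, that is, for $G(1,1,n)$ and $G(2,1,n)$. In particular the pure cactus group $\pi_1(\overline M_{0,n+1}(\R))$ is residually torsion-free nilpotent and bi-orderable. In type $A$ we also prove the infinitesimal statement: the Lie ring of Etingof, Henriques, Kamnitzer and Rains is torsion-free, is Koszul over every field, and embeds in the Drinfeld--Kohno Lie ring.

As a consequence, the real models of types $A$ and $B$ satisfy the Singer conjecture in every dimension.
\end{abstract}

\section{Introduction}

We begin with the objects to be compared. Let $G$ be a finite irreducible real reflection group. Our main examples are $G(1,1,n)=S_n$ and $G(2,1,n)$, of types $A_{n-1}$ and $B_n$.

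The reflection arrangement of $G$ gives two aspherical spaces. One is the complement of the complexified arrangement. Its fundamental group is the pure braid group $P_G$, the kernel of the projection from the braid group $B_G$ to $G$. The other is the minimal real compact wonderful model $\Y_G$ of De Concini and Procesi \cite{DCP}. Its fundamental group is the pure cactus group $\Gamma_G$, the kernel of the projection from the cactus group $J_G$ to $G$ (see \cite{DJS}). For $G=S_n$ we use the subscript $n$ in place of $G$. In this case the model is the real locus $\overline M_{0,n+1}(\R)$ of the moduli space of stable rational curves.

A generator of $J_G$ is an involution, while the corresponding half twist $\Delta\in B_G$ has infinite order. In the Malcev completion $\widehat P_G$, however, $\Delta^2$ has a unique square root, and $\Delta(\Delta^2)^{-1/2}$ is an involution. This device, due to Drinfeld \cite{Dr}, gives a homomorphism
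\[\varphi\colon J_G\longrightarrow \widehat B_G,\qquad \varphi(\Gamma_G)\subset\widehat P_G,\]
into a completion of the braid group (see \cite{EHKR} for type $A$ and \cite{RW} in general). Our subject is its injectivity.

\subsection{The interest of the groups $\Gamma_G$}

The homology of the real models is well understood. They are tiled by graph associahedra, and Gaiffi \cite{Ga} gave exponential formulas for the faces of these tilings and for the Euler characteristics in the classical types. The cohomology was computed by Etingof, Henriques, Kamnitzer and Rains \cite{EHKR}, by Rains \cite{Ra} and by Henderson and Rains \cite{HR}.

The fundamental groups matter in representation theory, since $J_n$ acts on $n$-fold tensor products in every coboundary category \cite{HK}. For modules over a quantum group it acts through $\varphi$. Section 3 of \cite{EHKR} studies $\Gamma_n$ as an analogue of $P_n$. It introduces a quadratic Lie ring $L_n$, dual to the cohomology of the real model. This ring maps onto $\gr\Gamma_n$ away from the prime $2$, and it has a homomorphism
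\[\xi\colon L_n\longrightarrow\tk_n=\gr P_n\]
to the Drinfeld--Kohno Lie ring, which is the leading term of $\varphi$. The problems arising there concern the Koszul property and the torsion of $L_n$, its equality with $\gr\Gamma_n$, the residual nilpotence of $\Gamma_n$, and the injectivity of the comparison with braids.

Khoroshkin and Willwacher \cite{KW} proved the Koszul property over $\Q$ and determined $\gr\Gamma_n\otimes\Q$. Mostovoy \cite{Mo} embedded $\Gamma_n$ in a right-angled Coxeter group. He deduced that $\Gamma_n$ is residually nilpotent, and that a subgroup whose index is a large power of $2$ is residually torsion-free nilpotent. Yu \cite{Yu} showed that the groups $J_G$ are linear. Rouquier and White \cite{RW} used $\varphi$ to map $J_G$ to Lusztig's asymptotic algebra (see also \cite{DSP}), and in their Section 4 they record the faithfulness of $\varphi$ as unknown.

\subsection{An approach by square roots and partitions}

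We prove that $\varphi$ is injective in types $A$ and $B$ (Theorems \ref{teo:A} and \ref{teo:B}). Through $\varphi$, a cactus acts on the Malcev completion of a free group, and each of its letters extracts a square root. We show that along a reduced word every one of these roots is new. The external input is Jaikin-Zapirain's theorem on free $\Q$-groups \cite{JZ}, which allows us to compute in an iterated amalgam.

In Section \ref{sec:series} we prove that $\xi$ is injective over $\Z$ and over every field (Theorem \ref{teo:lie}). This part is independent of the preceding one. The cohomology ring of the real model is graded by set partitions, and the partitions that separate a given set provide a short proof of the Koszul property in all characteristics. The same proof applies to a larger algebra carrying a differential. The Poincar\'e--Birkhoff--Witt theorem for that algebra, combined with the extended action of $S_{n+1}$, gives the embedding.

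In Section \ref{sec:L2} we deduce that the $L^2$-Betti numbers of the real models of types $A$ and $B$ vanish outside the middle dimension (Theorem \ref{teo:singer}), as the Singer conjecture predicts for closed aspherical manifolds. Here one needs the whole group $\Gamma_G$ to be residually a $p$-group for an odd prime $p$, which the right-angled embeddings do not provide.

We do not settle the injectivity of $\varphi$ in type $D$ or in the exceptional types.

\section{Models}

This section collects the constructions and the known results used later.

\subsection{Real compact models and cactus groups}
\label{sub:models}

Let $V$ be a real vector space and let $\G$ be a building set of subspaces of $V^*$, in the sense of \cite{DCP}. The model $\Y_\G$ is the closure of the complement of the subspaces $\Proj(A^\perp)$, $A\in\G$, in
\[\Proj(V)\times\prod_{A\in\G}\Proj(V/A^\perp).\]
It is a closed manifold of dimension $\dim V-1$. The model $\Y_G$ corresponds to the building set of irreducibles of the reflection arrangement.

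Call two connected subdiagrams $I,K$ of the Coxeter diagram \emph{compatible} if one contains the other, or if they are disjoint and not adjacent. Let $w_I$ be the longest element of the parabolic subgroup of $I$. We write $K^I$ for the image of $K$ under conjugation by $w_I$ if $K\subset I$, and we put $K^I=K$ otherwise.

\begin{defin}
The cactus group $J_G$ has a generator $s_I$ for each nonempty connected subdiagram $I$, and relations
\begin{equation}\label{eq:cactus}
s_I^2=1,\qquad s_Is_K=s_{K^I}s_{I^K}\quad\text{for $I,K$ compatible}.
\end{equation}
The pure cactus group $\Gamma_G$ is the kernel of the map $J_G\to G$, $s_I\mapsto w_I$.
\end{defin}

By \cite{DJS} (see also \cite{De,HK} for type $A$) one has $\Gamma_G\cong\pi_1(\Y_G)$.

For a finitely generated group $H$, let $\widehat H$ be its Malcev completion over $\Q$. It is an inverse limit of torsion-free nilpotent groups, and each of its elements has a unique $k$-th root for every $k\geq1$. Pushing out the extension $1\to P_G\to B_G\to G\to 1$ along $P_G\to\widehat P_G$ gives a group $\widehat B_G$. Let $\Delta_I\in B_G$ be the positive lift of $w_I$. Then
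\[\varphi(s_I)=\Delta_I(\Delta_I^2)^{-1/2}\]
defines a homomorphism $J_G\to\widehat B_G$ that commutes with the projections to $G$ \cite[Section 2]{RW}.

\subsection{Square roots over a free group}

An element of a group is a \emph{proper power} if it equals $u^k$ with $k\geq 2$. If $c\in H$ has infinite order, we write
\[H[\sqrt c\,]=H*_{c=z^2}\langle z\rangle .\]
This group acts on a tree $\T'$ with vertices the cosets of $H$ and edges the cosets of $\langle z\rangle$. The base edge $e$ joins the vertices $H$ and $zH=z^{-1}H$. Its stabilizer is $\langle z\rangle$, and $z$ exchanges its endpoints. The edges at the vertex $H$ are the $he$ with $h\in H/\langle c\rangle$. The barycentric subdivision of $\T'$ is the usual Bass--Serre tree \cite{Se}.

\begin{lem}\label{lem:amalgam}
\begin{enumerate}
\item Two elements of $H$ that are conjugate in $H[\sqrt c\,]$ are conjugate in $H$.
\item If $h\in H$ is a proper power in $H[\sqrt c\,]$, then it is a proper power in $H$ or it is conjugate in $H$ to $c^{\pm1}$.
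\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $h$ and $\gamma^{-1}h\gamma$ lie in $H$ and that $\gamma\notin H$. Then $h$ fixes the path from $H$ to $\gamma H$. If the first edge of this path is $h_1e$, then $h'=h_1^{-1}hh_1$ lies in $\langle c\rangle$ and so commutes with $z$. Writing $\gamma=h_1z\gamma'$, we get $\gamma^{-1}h\gamma=\gamma'^{-1}h'\gamma'$, and $\gamma'H$ is closer to $H$ than $\gamma H$ is. This proves (1) by induction.

A root of $h$ fixes a vertex or inverts an edge, so it is conjugate into $H$ or into $\langle z\rangle$. In the first case $h$ is a proper power in $H$, by (1). In the second case $h$ is conjugate to some $z^l$. The map to $\Z/2$ that kills $H$ but not $z$ shows that $l$ is even. By (1), $h$ is conjugate in $H$ to $c^{l/2}$, and (2) follows.
\end{proof}

\begin{defin}
Let $F$ be a free group of finite rank. A \emph{tower} over $F$ is a chain $F=H_0\subset H_1\subset\dots\subset H_m$ in which $H_j=H_{j-1}[\sqrt{c_j}\,]$ and $c_j$ is not a proper power in $H_{j-1}$.
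\end{defin}

A \emph{$\Q$-group} is a group in which every element has a unique $k$-th root for all $k\geq 1$. Let $F^\Q$ be the free $\Q$-group on a basis of $F$. We use the following results.
\begin{itemize}
\item If $H$ is torsion-free hyperbolic and $c\in H$ is not a proper power, then $H[\sqrt c\,]$ is torsion-free hyperbolic. Every torsion-free hyperbolic group embeds in a $\Q$-group. See \cite{KM,MR}; the construction goes back to Baumslag \cite{Ba}.
\item The group $F^\Q$ is residually torsion-free nilpotent (Jaikin-Zapirain \cite{JZ}).
\end{itemize}

\begin{prop}\label{prop:tower}
For every tower over $F$, the inclusion $F\to\widehat F$ extends uniquely to a homomorphism $H_m\to\widehat F$, and this homomorphism is injective.
\end{prop}

\begin{proof}
A homomorphism from $F$ to a $\Q$-group extends uniquely to $H_m$, and also to $F^\Q$. Hence an embedding of $H_m$ in a $\Q$-group factors through the natural map $H_m\to F^\Q$, which is therefore injective. So every $h\neq1$ in $H_m$ survives in a finitely generated torsion-free nilpotent quotient $N$. The map $F\to \widehat N$ extends to $\widehat F$. By uniqueness, $H_m\to N\subset\widehat N$ factors through $H_m\to\widehat F$, and $h$ survives in $\widehat F$.
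\end{proof}

\section{The braid case}

Let $G=S_n$. We identify the connected subdiagrams with the intervals $I\subset\{1,\dots,n\}$ that have at least two elements. Two intervals are compatible when they are nested or disjoint. For $K\subset I$, the interval $K^I$ is the mirror image of $K$ in $I$.

\begin{defin}
An interval $K$ \emph{cancels} in a word $(I_1,\dots,I_j)$ if $j\geq1$ and one of the following holds:
\begin{itemize}
\item $K=I_j$;
\item $K$ is compatible with $I_j$, and $K^{I_j}$ cancels in $(I_1,\dots,I_{j-1})$.
\end{itemize}
A word $(I_1,\dots,I_m)$ is \emph{reduced} if no $I_j$ cancels in $(I_1,\dots,I_{j-1})$.
\end{defin}

If $K$ cancels in $(I_1,\dots,I_j)$, then \eqref{eq:cactus} and induction show that $s_{I_1}\cdots s_{I_j}s_K$ is a product of $j-1$ generators. So a shortest word representing an element of $J_n$ is reduced.

Let $F$ be free on $x_1,\dots,x_{n+1}$. The last generator only serves to avoid a special case for $I=\{1,\dots,n\}$. In the Artin action of $B_n$ on $F$, the $i$-th generator sends $x_i$ to $x_ix_{i+1}x_i^{-1}$, sends $x_{i+1}$ to $x_i$, and fixes the other letters. For $I=[p,q]$ put
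\[c_I=x_p\cdots x_q,\qquad A_I=\langle x_i: i\in I\rangle,\qquad D_I=\langle c_I,\ x_k: k\notin I\rangle .\]
Then
\begin{equation}\label{eq:split}
F=A_I*_{\langle c_I\rangle}D_I,
\end{equation}
and both factors are larger than $\langle c_I\rangle$.

The half twist $\Delta_I$ fixes $D_I$ pointwise and preserves $A_I$. If $u_k$ is the product of the first $k$ letters of $c_I$, then
\[\Delta_I(u_k)=c_I\,u_{|I|-k}^{-1}.\]
It follows that $\Delta_I^2$ acts on $A_I$ by $a\mapsto c_Iac_I^{-1}$, and that
\begin{equation}\label{eq:mirror}
\Delta_I(c_K)\text{ is conjugate to }c_{K^I}\text{ if $K$ is compatible with $I$.}
\end{equation}
If $K$ is not compatible with $I$, then $c_K$ is the product, in some order, of an element of $A_I\setminus\langle c_I\rangle$ and an element of $D_I\setminus\langle c_I\rangle$. In that case $c_K$ is hyperbolic on the Bass--Serre tree of \eqref{eq:split}.

The automorphisms of $\widehat F$ that are trivial on its abelianization form a prounipotent group, and $P_n$ maps into it. So the Artin action extends to an action of $\widehat B_n$ on $\widehat F$. By uniqueness of roots, $(\Delta_I^2)^{1/2}$ conjugates the letters of $I$ by $c_I^{1/2}$ and fixes the others. This is a fractional Dehn twist of the kind studied in \cite{MT}. Therefore $\varphi(s_I)$ acts by the automorphism $\sigma_I$ given by
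\begin{equation}\label{eq:sigma}
\sigma_I(a)=c_I^{-1/2}\,\Delta_I(a)\,c_I^{1/2}\quad(a\in A_I),\qquad\quad \sigma_I(b)=b\quad(b\in D_I).
\end{equation}

Given a word $(I_1,\dots,I_m)$, put $\alpha_0=\mathrm{id}$, $H_0=F$ and
\[\alpha_j=\sigma_{I_1}\circ\dots\circ\sigma_{I_j},\qquad z_j=\alpha_{j-1}(c_{I_j})^{1/2},\qquad H_j=\langle H_{j-1},z_j\rangle\subset\widehat F .\]
By \eqref{eq:sigma} and induction, $\alpha_j(F)\subset H_j$.

\begin{prop}\label{prop:main}
Suppose that the word is reduced. Then for $0\leq j\leq m$:
\begin{itemize}
\item[(a)] $H_0\subset\dots\subset H_j$ is a tower, with the $z_i$ as adjoined roots;
\item[(b)] if $u,u'\in F$ and $\alpha_j(u),\alpha_j(u')$ are conjugate in $H_j$, then $u,u'$ are conjugate in $F$;
\item[(c)] if $\alpha_j(c_K)$ is a proper power in $H_j$, then $K$ cancels in $(I_1,\dots,I_j)$;
\item[(d)] if $j\geq 1$, then $\alpha_j(F)\not\subset H_{j-1}$.
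\end{itemize}
\end{prop}

\begin{proof}
The case $j=0$ is clear, since $c_K$ is not a proper power in $F$. Assume the statement for $j-1$, and abbreviate
\[I=I_j,\quad A=A_I,\quad D=D_I,\quad \alpha=\alpha_{j-1},\quad H=H_{j-1},\quad c=\alpha(c_I),\quad z=z_j .\]
The word is reduced, so (c) for $j-1$ shows that $c$ is not a proper power in $H$. By Proposition \ref{prop:tower} we have $H_j=H[\sqrt c\,]$. This proves (a).

Let $\T$ be the Bass--Serre tree of \eqref{eq:split} and let $\T'$ be the tree of $H[\sqrt c\,]$. By \eqref{eq:sigma}, $\alpha_j(D)=\alpha(D)$ and $\alpha_j(A)=z^{-1}\alpha(A)z$. So there is an $\alpha_j$-equivariant map $f\colon\T\to\T'$ that sends the vertex $D$ to $H$, the vertex $A$ to $z^{-1}H$, and the base edge to $e$. The edges of $\T$ at these two vertices are sent to
\begin{equation}\label{eq:edges}
\alpha(b)e\quad(b\in D/\langle c_I\rangle)\qquad\text{and}\qquad z^{-1}\alpha(a)e\quad(a\in A/\langle c_I\rangle).
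\end{equation}
Since $\alpha$ is injective, $f$ is locally injective, and hence is an embedding.

We claim that \emph{an element $\gamma\in H_j$ that maps two distinct adjacent edges $e_1,e_2$ of $f(\T)$ into $f(\T)$ lies in $\alpha_j(F)$.} As $F$ is transitive on the edges of $\T$, we may multiply $\gamma$ on both sides by elements of $\alpha_j(F)$ and assume that $e_1=\gamma e_1=e$. Then $\gamma\in\langle z\rangle$. The even powers of $z$ lie in $\alpha_j(F)$, because $c=\alpha_j(c_I)$. Suppose that $\gamma$ is an odd power, so that it exchanges the endpoints of $e$. After replacing $(\gamma,e_2)$ by $(\gamma^{-1},\gamma e_2)$ if necessary, \eqref{eq:edges} gives
\[e_2=\alpha(b)e,\qquad \gamma e_2=z^{-1}\alpha(a)e,\qquad b\in D\setminus\langle c_I\rangle,\quad a\in A .\]
Write $\gamma=z^{-1}c^k$. Then $\alpha(a^{-1}c_I^kb)\in H\cap\langle z\rangle=\langle c\rangle$, so $b\in A\cap D=\langle c_I\rangle$. This contradiction proves the claim.

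Now take $u\in F$. There are two possibilities.
\begin{itemize}
\item If $u$ is hyperbolic on $\T$, then $\alpha_j(u)$ is hyperbolic on $\T'$ and its axis lies in $f(\T)$. In particular $\alpha_j(u)\notin H$. Such elements $u$ exist, so (d) holds.
\item If $u$ is elliptic, it is conjugate into $A$ or into $D$. By \eqref{eq:sigma}, $\alpha_j(u)$ is then conjugate in $H_j$ to the element $\alpha(\Delta_Iu)$ of $H$.
\end{itemize}

To prove (b), suppose that $\gamma\in H_j$ conjugates $\alpha_j(u)$ to $\alpha_j(u')$. Then $u$ and $u'$ are of the same type. If they are hyperbolic, $\gamma$ maps one axis to the other. So $\gamma\in\alpha_j(F)$ by the claim, and $u,u'$ are conjugate. If they are elliptic, Lemma \ref{lem:amalgam}(1) shows that $\alpha(\Delta_Iu)$ and $\alpha(\Delta_Iu')$ are conjugate in $H$, and we conclude by (b) for $j-1$.

To prove (c), suppose that $\alpha_j(c_K)=\gamma^k$ with $k\geq2$. If $c_K$ were hyperbolic, $\gamma$ would preserve the axis of $\alpha_j(c_K)$ and would lie in $\alpha_j(F)$. Then $c_K$ would be a proper power in $F$, which is false. So $c_K$ is elliptic, and $K$ is compatible with $I$. By \eqref{eq:mirror}, $\alpha(c_{K^I})$ is a proper power in $H_j$, and we apply Lemma \ref{lem:amalgam}(2) to it.

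If it is a proper power in $H$, then $K^I$ cancels in $(I_1,\dots,I_{j-1})$ by induction. Otherwise it is conjugate in $H$ to $\alpha(c_I)^{\pm1}$. By (b) for $j-1$, the element $c_{K^I}$ is then conjugate to $c_I^{\pm1}$ in $F$. Abelianizing gives $K^I=I$, that is, $K=I$. In both cases $K$ cancels in $(I_1,\dots,I_j)$.
\end{proof}

By (d), a nonempty reduced word acts nontrivially on $\widehat F$. Every nontrivial element of $J_n$ is represented by such a word, so we have proved:

\begin{teo}\label{teo:A}
For every $n$, the homomorphism $\varphi\colon J_n\to\widehat B_n$ is injective. In particular $\pi_1(\overline M_{0,n+1}(\R))$ embeds in the Malcev completion of the pure braid group $P_n$.
\end{teo}

\section{Extension to $G(2,1,n)$}

Let $G=G(2,1,n)$, and label $2n$ strands by $-n,\dots,-1,1,\dots,n$. A connected subdiagram of type $B_n$ corresponds to a set of intervals $\mathbf I=\{I,-I\}$, where either $I=-I$, or $I$ and $-I$ are disjoint.

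Two subdiagrams $\mathbf I$ and $\mathbf K=\{K,-K\}$ are compatible exactly when $K$ is compatible with every member of $\mathbf I$. In that case one obtains a member of $\mathbf K^{\mathbf I}$ by reflecting $K$ in the member of $\mathbf I$ that contains it, or by leaving $K$ unchanged if there is none.

\begin{teo}\label{teo:B}
For $G=G(2,1,n)$, the homomorphism $\varphi\colon J_G\to\widehat B_G$ is injective.
\end{teo}

\begin{proof}
Folding the diagram $A_{2n-1}$ gives a homomorphism from $B_G$ to the braid group on $2n$ strands. It sends pure braids to pure braids, and it sends $\Delta_{\mathbf I}$ to the product of the commuting half twists $\Delta_I$, $I\in\mathbf I$. It therefore extends to the completions and sends $\varphi(s_{\mathbf I})$ to $\prod_{I\in\mathbf I}\varphi(s_I)$.

Expand a word $(\mathbf I_1,\dots,\mathbf I_l)$ by listing the members of each letter. We claim that if $K\in\mathbf K$ cancels in the expanded word, then $s_{\mathbf I_1}\cdots s_{\mathbf I_l}s_{\mathbf K}$ is a product of $l-1$ generators. This is clear if $\mathbf K=\mathbf I_l$. Otherwise $K\notin\mathbf I_l$. Distinct members of $\mathbf I_l$ are disjoint, so a reflection in one of them cannot turn $K$ into the other. Hence $K$ is compatible with every member of $\mathbf I_l$, and a member of $\mathbf K^{\mathbf I_l}$ cancels in the expansion of $(\mathbf I_1,\dots,\mathbf I_{l-1})$. The claim follows from \eqref{eq:cactus} and induction.

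Now take a shortest word for a nontrivial element of $J_G$. Suppose that a letter $K$ of its expansion cancels in the part preceding it. The other member of the same set $\mathbf K$, if there is one, is disjoint from $K$. So $K$ cancels in the expansion of the earlier sets, and the claim contradicts minimality. Thus the expansion is reduced, and it acts nontrivially by Proposition \ref{prop:main}(d).
\end{proof}

\begin{cor}\label{cor:rtfn}
For $G=G(1,1,n)$ and $G=G(2,1,n)$, the group $\pi_1(\Y_G)$ is residually torsion-free nilpotent. Hence it is bi-orderable, and it is residually a finite $p$-group for every prime $p$.
\end{cor}

\begin{proof}
It is a finitely generated subgroup of $\widehat P_G$. Torsion-free nilpotent groups are bi-orderable, and this property passes to products and subgroups. Finitely generated torsion-free nilpotent groups are residually finite $p$-groups for all $p$ \cite{Gr}.
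\end{proof}

\section{Lower central series}
\label{sec:series}

The Drinfeld--Kohno Lie ring $\tk_n=\gr P_n$ has generators $t_{ij}=t_{ji}$ for $1\leq i\neq j\leq n$. Its relations are $[t_{ij},t_{kl}]=0$ and $[t_{ij},t_{ik}+t_{jk}]=0$, for distinct indices. It is the semidirect product of $\tk_{n-1}$ and the free Lie ring on $t_{1n},\dots,t_{n-1,n}$ (see \cite{Ko,FR}).

\begin{defin}[see \cite{EHKR}, where the subscript is $n+1$]
The Lie ring $L_n$ has generators $\nu_{ijk}$, antisymmetric in three distinct indices from $\{1,\dots,n\}$. Its relations, for distinct indices, are
\begin{equation}\label{eq:L}
[\nu_{ijk},\nu_{pqr}]=0,\qquad[\nu_{ijk},\nu_{pqi}+\nu_{pqj}+\nu_{pqk}]=0 .
\end{equation}
\end{defin}

Symbols with a repeated index are understood to be zero. The element $[t_{ij},t_{jk}]$ is antisymmetric in $i,j,k$ and commutes with $[t_{pq},t_{qi}+t_{qj}+t_{qk}]$. So there is a homomorphism
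\[\xi\colon L_n\to\tk_n,\qquad \xi(\nu_{ijk})=[t_{ij},t_{jk}] .\]

Put $\nu_{ij0}=-\sum_{k=1}^n\nu_{ijk}$ and extend by antisymmetry. Then $\sum_{k=0}^n\nu_{ijk}=0$ for all $i,j\in\{0,\dots,n\}$, and \eqref{eq:L} says exactly that generators indexed by disjoint triples of $\{0,\dots,n\}$ commute. This presentation is invariant under $S_{n+1}$. Consequently \eqref{eq:L} \emph{is also a presentation of $L_n$ when the indices range over}
\[N=\{0,1,\dots,n-1\}.\]
We shall work with this second index set. Fix a field $\K$. Enveloping algebras, denoted by $U$, are taken over $\K$.

\subsection{Partitions that separate a set}

Consider the exterior algebra over $\K$ on symbols $\omega_{ijk}$, antisymmetric in $i,j,k\in N$. Let $\Lambda$ be its quotient by the relations, for distinct indices,
\begin{gather}
\omega_{ijk}\omega_{ijl}=0,\label{eq:two}\\
\omega_{ijk}\omega_{klm}+\omega_{jkl}\omega_{lmi}+\omega_{klm}\omega_{mij}+\omega_{lmi}\omega_{ijk}+\omega_{mij}\omega_{jkl}=0.\label{eq:five}
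\end{gather}
For $\K=\Q$ this is the cohomology ring of $\overline M_{0,n+1}(\R)$. We need two facts from \cite[Sections 2 and 3]{EHKR}. They are proved there over $\Z$, where $\Lambda$ is a free module. The first is that the quadratic dual of $\Lambda$ is $U(L_n)$. The second is that the Hilbert series of $\Lambda$ is
\begin{equation}\label{eq:poincare}
\prod_{1\leq i<n/2}\bigl(1+(n-2i)^2t\bigr).
\end{equation}

A monomial of $\Lambda$ determines a set of triples in $N$, whose connected components form a partition $\pi$ of $N$. The relations respect this partition, so $\Lambda=\bigoplus_\pi\Lambda[\pi]$.

\begin{lem}\label{lem:path}
If $i\neq j$ lie in the same block of $\pi$, then $\Lambda[\pi]\subset\sum_x\omega_{ijx}\Lambda$.
\end{lem}

\begin{proof}
Given a monomial, choose a shortest chain $i=u_0,u_1,\dots,u_l=j$ in which consecutive terms lie in a common triple. If $l=1$ we are done. Otherwise the first two triples are $\{u_0,a,u_1\}$ and $\{u_1,b,u_2\}$, with $a\neq u_2$ and $b\neq u_0$. If $a=b$, the monomial is zero. If $a\neq b$, apply \eqref{eq:five} to $(u_0,a,u_1,b,u_2)$. Each of the other four terms has a triple containing both $u_0$ and $u_2$, so we can use induction on $l$.
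\end{proof}

We say that $\pi$ \emph{separates} a nonempty subset $S\subset N$ if no block contains two elements of $S$. Let $\Lambda_S$ be the quotient of $\Lambda$ by the $\omega_{ijx}$ with $i,j\in S$. By the lemma,
\[\Lambda_S=\bigoplus_{\pi\text{ separates }S}\Lambda[\pi].\]
In particular $\Lambda_S=\Lambda$ if $|S|=1$, and $\Lambda_N=\K$. We write $M(-1)$ for a graded module $M$ with its degrees raised by one.

\begin{prop}\label{prop:seq}
For $j\notin S$, multiplication by the elements $\omega_{ijx}$ gives an exact sequence of right $\Lambda$-modules
\begin{equation}\label{eq:seq}
0\longrightarrow\bigoplus_{i\in S,\ x\notin S\cup\{j\}}\Lambda_{S\cup\{j,x\}}(-1)\longrightarrow\Lambda_S\longrightarrow\Lambda_{S\cup\{j\}}\longrightarrow0 .
\end{equation}
\end{prop}

\begin{proof}
Suppose that $\pi$ does not separate $S\cup\{j,x\}$. If it joins two of $i,j,x$, then $\omega_{ijx}\Lambda[\pi]=0$ by Lemma \ref{lem:path} and \eqref{eq:two}. Otherwise the monomials of $\omega_{ijx}\Lambda[\pi]$ join two elements of $S$, so they vanish in $\Lambda_S$. Hence the first map is well defined. Exactness in the middle and on the right holds by definition.

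Injectivity follows by counting dimensions. Define polynomials by $q_n=q_{n-1}=1$ and
\[q_s=q_{s+1}+s(n-1-s)\,t\,q_{s+2}\qquad(1\leq s\leq n-2).\]
By descending induction, the Hilbert series of $\Lambda_S$ is bounded coefficientwise by $q_{|S|}$. Moreover, if equality holds for $S$, then \eqref{eq:seq} is exact and equality holds for $S\cup\{j\}$.

Let $M$ be Sylvester's tridiagonal matrix of size $n-1$, with zero diagonal, $M_{s,s+1}=s$ and $M_{s+1,s}=n-1-s$. The recursion gives $q_1(-y^2)=\det(1-yM)$. The matrix $M$ represents $e+f\in\mathfrak{sl}_2$ in the irreducible module of dimension $n-1$, so its eigenvalues are $n-2,n-4,\dots,2-n$. Thus $q_1$ is the polynomial \eqref{eq:poincare}. Equality holds for $|S|=1$, and therefore for all $S$.
\end{proof}

\begin{es}
For $n=5$ the recursion gives $q_3=1+3t$, $q_2=1+7t$ and $q_1=1+10t+9t^2$. The last of these is the Poincar\'e polynomial of the threefold $\overline M_{0,6}(\R)$.
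\end{es}

\subsection{A Koszul algebra with a differential}

\begin{defin}
Adjoin to $\Lambda$ exterior generators $\e_1,\dots,\e_{n-1}$ of degree one, and put $\e_0=0$. Let $\Omega$ be the quotient of the resulting algebra by the relations
\begin{equation}\label{eq:eps}
\omega_{ijk}(\e_i-\e_j)=0\qquad(i,j,k\in N).
\end{equation}
\end{defin}

This is a ternary analogue of the Kriz model of a configuration space \cite{Kr}. Bezrukavnikov \cite{Be} used the Koszul property of that model to study braid groups of surfaces.

On $\Lambda[\pi]$, the relations \eqref{eq:eps} identify $\e_i$ with $\e_j$ whenever $i$ and $j$ lie in the same block. Let $E_{\pi,S}$ be the exterior algebra with one generator for each block of $\pi$ that is disjoint from $S$. Then $\Omega=\bigoplus_\pi\Lambda[\pi]\otimes E_{\pi,\{0\}}$.

\begin{prop}\label{prop:koszul}
The algebras $\Lambda$ and $\Omega$ are Koszul.
\end{prop}

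\begin{proof}
We follow the method of Koszul filtrations \cite{CTV}. For $0\in S$, let $\Omega_S$ be the quotient of $\Omega$ by the $\omega_{ii'x}$ and the $\e_i$ with $i,i'\in S$. For $j\notin S$, let $\Omega_{S,j}$ be the quotient of $\Omega_S$ by the $\omega_{ijx}$ with $i\in S$. Then
\[\Omega_S=\bigoplus_{\pi\text{ separates }S}\Lambda[\pi]\otimes E_{\pi,S},\qquad
\Omega_{S,j}=\bigoplus_{\pi\text{ separates }S\cup\{j\}}\Lambda[\pi]\otimes E_{\pi,S}.\]
Suppose that $i\in S$ and that $\pi$ is obtained from $\pi'$ by merging the blocks of $i,j,x$. Then $E_{\pi,S}=E_{\pi',S\cup\{j,x\}}$. Applying \eqref{eq:seq} to each partition separately, we obtain the first of the two exact sequences
\begin{gather*}
0\longrightarrow\bigoplus_{i\in S,\ x\notin S\cup\{j\}}\Omega_{S\cup\{j,x\}}(-1)\longrightarrow\Omega_S\longrightarrow\Omega_{S,j}\longrightarrow0,\\
0\longrightarrow\Omega_{S\cup\{j\}}(-1)\xrightarrow{\ \e_j\ }\Omega_{S,j}\longrightarrow\Omega_{S\cup\{j\}}\longrightarrow0 .
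\end{gather*}
The second is exact because $\e_j$ is one of the exterior generators in every summand of $\Omega_{S,j}$.

We prove by induction on $p$ that $\Tor_p^\Omega(M,\K)$ is concentrated in degree $p$ for all the modules $M=\Omega_S$ and $M=\Omega_{S,j}$. They are cyclic, which settles $p=0$. Each of our sequences $0\to M'(-1)\to M\to M''\to0$ gives an exact sequence
\[\Tor_p^\Omega(M,\K)\longrightarrow\Tor_p^\Omega(M'',\K)\longrightarrow\Tor_{p-1}^\Omega(M',\K)(-1).\]
By induction, the assertion for $p$ therefore passes from $M$ to $M''$. It holds for $\Omega_{\{0\}}=\Omega$, and every module in our family is reached from this one in finitely many such steps. Since $\Omega_N=\K$, the algebra $\Omega$ is Koszul. The same induction applies to $\Lambda$, using \eqref{eq:seq}.
\end{proof}

\begin{lem}\label{lem:d}
There is a graded derivation $d$ of $\Omega$, with $d^2=0$, such that
\[d\e_i=0,\qquad d\omega_{ijk}=\e_i\e_j+\e_j\e_k+\e_k\e_i .\]
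\end{lem}

\begin{proof}
Denote the last expression by $\eta_{ijk}$. It is antisymmetric in $i,j,k$ and equals $(\e_i-\e_j)(\e_j-\e_k)$. So $\eta_{ijk}(\e_i-\e_j)=0$, and $d$ respects \eqref{eq:eps}. Both $\eta_{ijk}$ and $\eta_{ijl}$ are divisible by $\e_i-\e_j$, so $d$ respects \eqref{eq:two}. Applying $d$ to \eqref{eq:five} gives the cyclic sum of the terms
\[\omega_{ijk}(\eta_{lmi}-\eta_{lmk})=\omega_{ijk}(\e_l-\e_m)(\e_k-\e_i)=0 .\]
Finally, $d^2$ is a derivation that vanishes on the generators.
\end{proof}

We recall the Poincar\'e--Birkhoff--Witt theorem in the form that we need (see \cite{BG} and \cite[Chapter 5]{PP}). Let $\Omega$ be a Koszul algebra with a derivation $d$ of degree one and square zero. Put $X=\Omega_1^*$ and $R=\Omega_2^*\subset X\otimes X$, and let $\delta\colon R\to X$ be the transpose of $d$. Consider the algebras
\[\Omega^!=T(X)/(R),\qquad \widetilde U=T(X)/(r-\delta(r):r\in R),\]
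and filter $\widetilde U$ by degree. The theorem states that the natural map $\Omega^!\to\gr\widetilde U$ is an isomorphism.

In our case $X$ has the basis $\nu_{ijk},e_1,\dots,e_{n-1}$, dual to the $\omega_{ijk}$ and the $\e_i$. The algebra $\widetilde U$ is defined by the relations \eqref{eq:L} with indices in $N$, together with
\begin{align}
[\nu_{ijk},e_l]&=0&&(l\notin\{0,i,j,k\}),\label{eq:r1}\\
[\nu_{ijk},e_i+e_j+e_k]&=0&&(i,j,k\neq0),\label{eq:r2}\\
[e_i,e_j]&=\sum_{k\in N}\nu_{ijk}&&(i,j\neq0).\label{eq:r3}
\end{align}
The right side of \eqref{eq:r3} equals $-\nu_{ijn}$. The algebra $\Omega^!$ is obtained by replacing it with zero.

\subsection{The embedding in the Drinfeld--Kohno Lie ring}

\begin{teo}\label{teo:lie}
Over every field, the algebra $U(L_n)$ is Koszul and $\xi\colon U(L_n)\to U(\tk_n)$ is injective. The Lie ring $L_n$ is a free abelian group, and $\xi$ identifies it with a direct summand of the abelian group $\tk_n$.
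\end{teo}

\begin{proof}
The algebra $U(L_n)$ is Koszul because its quadratic dual $\Lambda$ is.

The natural map $U(L_n)\to\Omega^!$ has a left inverse, which sends every $e_i$ to zero. Under the isomorphism $\Omega^!\cong\gr\widetilde U$, it is the associated graded map of $U(L_n)\to\widetilde U$. So $U(L_n)$ embeds in $\widetilde U$.

Next we check that $\xi$ extends to a homomorphism
\[\widetilde\xi\colon\widetilde U\to U(\tk_n),\qquad e_i\mapsto t_{in}.\]
Relation \eqref{eq:r3} becomes $[t_{in},t_{jn}]=-[t_{ij},t_{jn}]$, which holds. Relation \eqref{eq:r2} holds because $t_{ij}$ and $t_{jk}$ commute with $t_{in}+t_{jn}+t_{kn}$. Relation \eqref{eq:r1} is clear when $i,j,k\neq0$. In the remaining case we have
\[\xi(\nu_{ij0})=-\Bigl[t_{ij},\ (t_{jl}+t_{jn})+\sum_{k\notin\{0,i,j,l,n\}}t_{jk}\Bigr],\]
and both entries of this bracket commute with $t_{ln}$.

We now use induction on $n$, the case $n\leq2$ being trivial. By \eqref{eq:r3}, the algebra $\widetilde U$ is generated by the $e_i$ and by the $\nu_{ijk}$ with $1\leq i,j,k\leq n-1$. For distinct indices in this range, \eqref{eq:r1} and \eqref{eq:r3} give
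\[[\nu_{ijk},e_k]=\sum_{r\in N}[\nu_{ijr},e_k]=[[e_i,e_j],e_k].\]
So in any monomial in these generators the $\nu$'s can be moved to the right. In other words, the multiplication map
\[\mu\colon\K\langle e_1,\dots,e_{n-1}\rangle\otimes U(L_{n-1})\longrightarrow\widetilde U\]
is surjective. On the other hand,
\[U(\tk_n)=\K\langle t_{1n},\dots,t_{n-1,n}\rangle\otimes U(\tk_{n-1}),\]
and with respect to this decomposition $\widetilde\xi\circ\mu=\mathrm{id}\otimes\xi$. This map is injective by induction. Hence $\widetilde\xi$ is injective, and so is its restriction to $U(L_n)$.

In particular $L_n\otimes\F_p\to\tk_n\otimes\F_p$ is injective for every prime $p$. In each degree, $L_n$ is finitely generated and $\tk_n$ is free of finite rank. If $L_n$ had $p$-torsion, some torsion element would be nonzero modulo $p$ and would map to zero. So $L_n$ is free, and injectivity modulo all primes shows that $\xi$ is split injective.
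\end{proof}

\begin{cor}
There is an isomorphism $\gr\Gamma_n\otimes\Z[\frac12]\cong L_n\otimes\Z[\frac12]$. In particular the lower central series quotients of $\Gamma_n$ have no odd torsion. Moreover, $\varphi$ induces an injection $\widehat\Gamma_n\to\widehat P_n$ of Malcev completions.
\end{cor}

\begin{proof}
By \cite[Section 3]{EHKR} there is a surjection $\psi\colon L_n\otimes\Z[\frac12]\to\gr\Gamma_n\otimes\Z[\frac12]$. It sends the $\nu_{ijk}$ to the basis dual to the cohomology classes pulled back from the circle $\overline M_{0,4}(\R)$ by forgetting all strands except $i,j,k$.

Forgetting strands commutes with $\varphi$. The groups $\gr^1P_n$ and $\gr^2P_n$ are detected on two and on three strands, respectively. Since $\Gamma_2=1$, the map $\varphi$ sends $\Gamma_n$ into the second term of the lower central series of $\widehat P_n$. So it induces a map $\gr\varphi\colon\gr\Gamma_n\otimes\Z[\frac12]\to\tk_n\otimes\Q$ that doubles degrees, and
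\[\gr\varphi\,(\psi(\nu_{ijk}))=\lambda\,[t_{ij},t_{jk}]\]
for a constant $\lambda$ determined by the case $n=3$.

To see that $\lambda\neq0$, put $v=e^h$ and let the generators of $B_3$ act on $\Q[[h]]^2$ by $v-E_1$ and $v-E_2$. Here the $E_i$ are the Temperley--Lieb matrices of rank one, with $\operatorname{tr}E_i=v+v^{-1}$ and $\operatorname{tr}E_1E_2=1$. The elements $s_{[1,2]}$ and $s_{[2,3]}$ act by the reflections $1-2E_i/(v+v^{-1})$, whose product has trace $-1-h^2+O(h^4)$. So the pure cactus $(s_{[1,2]}s_{[2,3]})^3$ acts nontrivially modulo $h^3$, whereas the third term of the lower central series of $\widehat P_3$ acts trivially modulo $h^3$.

In degree $k$ we thus have $\gr\varphi\circ\psi=\lambda^k\xi$, which is injective by Theorem \ref{teo:lie}. Hence $\psi$ is an isomorphism and $\gr\varphi$ is injective. The injectivity of $\widehat\Gamma_n\to\widehat P_n$ follows.
\end{proof}

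Over $\Q$, the Koszul property and the first assertion of the corollary are the results of \cite{KW} mentioned in the Introduction.

\section{$L^2$-Betti numbers of the real models}
\label{sec:L2}

The Singer conjecture asserts that the $L^2$-Betti numbers $b_i^{(2)}$ of a closed aspherical manifold of dimension $m$ vanish for $i\neq m/2$ (see \cite[Chapter 11]{Lu}). We deduce it for our models from Corollary \ref{cor:rtfn} and a vanishing lemma. The lemma is a twisted variant of the blow-up computations of \cite{Ra}.

Let $\Oc$ be the local system with fibre $\F_3$ on the real projective space $\Proj(V)$ that is defined by the double cover $S(V)\to\Proj(V)$ and the sign character. We use the same symbol for its pullback to a model.

\begin{lem}\label{lem:vanishing}
For every real building set $\G$, one has $H^i(\Y_\G;\Oc)=0$ for $i<\frac12\dim\Y_\G$.
\end{lem}

\begin{proof}
We use induction on $|\G|$. On a projective space, the cohomology of $\Oc$ vanishes except possibly in the top degree.

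Let $A$ be a minimal element of $\G$, and put $c=\dim A$ and $m=\dim\Y_\G$. By \cite[Sections 3 and 4]{DCP}, the set $\G'=\G\setminus\{A\}$ is building, and $\Y_\G\to\Y_{\G'}$ is the blow-up of the proper transform $Z$ of $\Proj(A^\perp)$. Moreover $Z$ is the model of a building set for $A^\perp$ with fewer elements than $\G$, and the preimage of $Z$ is $Z\times\Proj(V/A^\perp)$.

If $Z$ is empty or $c$ is odd, the fibres of the blow-up are $\F_3$-acyclic and the cohomology does not change. Otherwise the Leray spectral sequence gives an exact sequence
\[H^i(\Y_{\G'};\Oc)\longrightarrow H^i(\Y_\G;\Oc)\longrightarrow H^{i-c+1}(Z;\Oc).\]
Since $c\geq2$, the inequality $i<m/2$ implies $i-c+1<(m-c)/2=\frac12\dim Z$. So both outer terms vanish by induction.
\end{proof}

\begin{teo}\label{teo:singer}
Let $G$ be $G(1,1,n)$ or $G(2,1,n)$, and let $m=\dim\Y_G$. Then $b_i^{(2)}(\Y_G)=0$ for all $i\neq m/2$. If $m$ is even, then $b_{m/2}^{(2)}(\Y_G)=(-1)^{m/2}\chi(\Y_G)$.
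\end{teo}

\begin{proof}
We may assume that $m\geq1$. As in \cite{BLLS}, we use coverings of prime power degree. By Corollary \ref{cor:rtfn}, there is a decreasing sequence of normal subgroups $N_k\subset\Gamma_G$ with trivial intersection, whose indices $d_k$ are powers of $3$. Let $Y_k$ be the corresponding coverings of $\Y_G$, and fix $i<m/2$.

All composition factors of $\F_3[\Gamma_G/N_k]$ are trivial. So Lemma \ref{lem:vanishing} gives
\[H^i(Y_k;\Oc)=H^i\bigl(\Y_G;\F_3[\Gamma_G/N_k]\otimes\Oc\bigr)=0 .\]
By universal coefficients, the same vanishing holds for the sign local system with fibre $\Q$. Let $Y_k'\to Y_k$ be the double cover pulled back from $S(V)$. We have shown that $b_i(Y_k')=b_i(Y_k)$. In particular, taking $i=0$, the space $Y_k'$ is connected.

The coverings $Y_k'$ also correspond to a decreasing sequence of normal subgroups with trivial intersection, of indices $2d_k$. L\"uck's approximation theorem \cite[Chapter 13]{Lu} applies to both sequences and gives
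\[b_i^{(2)}(\Y_G)=\lim_k\frac{b_i(Y_k')}{2d_k}=\frac12\lim_k\frac{b_i(Y_k)}{d_k}=\frac12\,b_i^{(2)}(\Y_G).\]
So $b_i^{(2)}(\Y_G)=0$ for $i<m/2$, and by Poincar\'e duality also for $i>m/2$. The last assertion holds because the alternating sum of the $L^2$-Betti numbers is the Euler characteristic.
\end{proof}

In types $A$ and $B$, the series for the Euler characteristics obtained in \cite[Section 7]{Ga} by counting faces of associahedra are therefore, up to signs, generating series for the $L^2$-Betti numbers.

\begin{es}
For odd $n$, all the $L^2$-Betti numbers of $\overline M_{0,n+1}(\R)$ vanish. For even $n$, evaluating \eqref{eq:poincare} at $t=-1$ shows that the only nonzero one is
\[b^{(2)}_{n/2-1}=(n-1)!!\,(n-3)!! .\]
For $n=4,6,8$ this gives $3$, $45$ and $1575$.
\end{es}

\begin{rem}
Lemma \ref{lem:vanishing} does not depend on the type. Thus the injectivity of $\varphi$ for $G(2,2,n)$, or for an exceptional group, would give Corollary \ref{cor:rtfn} and Theorem \ref{teo:singer} for that group with the same proofs.
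\end{rem}

\end{document}
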